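\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\noindent\textbf{Definition: }}
\newcommand\rem{\noindent\textbf{Remark: }}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title{Global existence and almost periodicity for the KP-II equation with small quasi-periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Abstract: We consider Deift's problem in two space dimensions. For the KP-II equation with small analytic quasi-periodic initial data whose horizontal frequency vector is diophantine, we prove that the solution exists for all time, stays analytic in a fixed strip, and is almost periodic in time. The vertical frequencies are arbitrary, and the strip can be taken as close as one likes to the initial one. The proof adapts to the heat operator the treatment of resonances which gives strong almost reducibility of cocycles, and deduces from it a lower bound on the period matrices of periodic approximations.

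\section{Introduction}

We study the KP-II equation
\begin{equation}\label{kp}
(u_t-6uu_x+u_{xxx})_x+3u_{yy}=0
\end{equation}
for real functions which are quasi-periodic in space:
$$u(x,y,t)=U(x\xi+y\eta,t),\qquad U(\theta,t)=\sum_{k\in\Z^d\setminus\{0\}}\hat U(k,t)e^{ik\cdot\theta}.$$
Here $d\geq1$ and $\xi,\eta\in\R^d$. A non-zero mean can be removed by a Galilean transformation. We suppose that $\xi$ is diophantine: for some $0<\kappa<1$ and $\tau\geq1$,
\begin{equation}\label{dc0}
|k\cdot\xi|\geq\kappa|k|^{-\tau}\quad\text{for all }k\neq0,\qquad |k|=|k_1|+\dots+|k_d|.
\end{equation}
With $\xi_k=k\cdot\xi$ and $\eta_k=k\cdot\eta$, the equation reads
\begin{equation}\label{kpf}
\partial_t\hat U(k)=i\Big(\xi_k^3-\frac{3\eta_k^2}{\xi_k}\Big)\hat U(k)+3i\xi_k\sum_{l}\hat U(l)\hat U(k-l).
\end{equation}
By a \textit{solution} we mean a real $U$ satisfying \eqref{kpf} for which $\sum|k||\hat U(k,t)|$ is locally bounded in $t$. Analytic functions are measured by
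$$|U|_r=\sum_k|\hat U(k)|e^{r|k|}.$$

Deift \cite{De} asked whether almost periodic initial data for the KdV equation give solutions which are almost periodic in time. Some restriction on the data is necessary \cite{CKV,F26}. In one space dimension the answer is positive for small analytic quasi-periodic data with diophantine frequencies. For KdV, global existence is due to Damanik and Goldstein \cite{DG2}, and almost periodicity to Binder, Damanik, Goldstein and Luki\'c \cite{BDGL}:

\begin{quote}
\textit{If $\xi$ is diophantine and $|\hat U_0(k)|\leq\epsilon e^{-r|k|}$ with $r\leq 1$ and $\epsilon$ small, then the KdV solution is global, satisfies $|\hat U(k,t)|\leq\sqrt{4\epsilon}\,e^{-r|k|/4}$, and is almost periodic in time.}
\end{quote}

\noindent Analogues have since been proved for the defocusing NLS equation \cite{FLLZ} and the defocusing mKdV equation \cite{LL}. All these results rest on the inverse spectral theory of a self-adjoint ordinary differential operator.

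The Lax operator of \eqref{kp} is the heat operator $\partial_y-\partial_x^2+u$, for which no such theory is available when $u$ is quasi-periodic. For doubly periodic data, global well-posedness is due to Bourgain \cite{B}, and almost periodicity in the analytic class to Krichever \cite{K} and to Feldman, Kn\"orrer and Trubowitz \cite{FKT}. Quasi-periodic solutions are known in special families given by theta functions, of finite genus (see \cite{DS}) or of infinite genus \cite{Du}. To our knowledge, even global existence was open for general small analytic quasi-periodic data. We prove the following.

\begin{thm}\label{main}
Let $\xi$ satisfy \eqref{dc0}, let $\eta\in\R^d$ and $0<r'<r$. There is $\epsilon_0>0$, depending only on $d,\kappa,\tau,|\xi|,r,r'$, with the following property. If $U_0$ is real, has zero mean and
$$|U_0|_r\leq\epsilon\leq\epsilon_0,$$
then \eqref{kpf} has a unique solution with initial value $U_0$, defined for all $t\in\R$. Moreover,
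\begin{enumerate}
\item $|U(\cdot,t)|_{r'}\leq\epsilon^{1/2}$ for all $t\in\R$;
\item the map $t\mapsto U(\cdot,t)$ is almost periodic for the norm $|\cdot|_{r'}$.
\end{enumerate}
\end{thm}

\noindent In particular $u$ is a classical solution of \eqref{kp} and is uniformly almost periodic in $(x,y,t)$. The threshold $\epsilon_0$ does not depend on $\eta$. For $\eta=0$ one obtains a new proof of the statement quoted above, with any rate $r'<r$ instead of $r/4$. Uniqueness is asserted among quasi-periodic solutions only; for KdV it is known in larger classes \cite{BDGL,CKV}.

\subsection*{Sketch of the proof and organization of the paper}

The main idea comes from Chavaudret's proof of strong almost reducibility \cite{Ch}, which refines Eliasson's scheme \cite{E}. Once a resonance has been removed, the resonant quantities are so close to each other that no resonance can occur up to a far higher order. The exponential cost of the removal is then negligible at the next scale, and a fixed strip of analyticity survives. Leguil, You, Zhao and Zhou \cite{LYZZ} used strong almost reducibility to bound the gaps of Schr\"odinger operators. We need a similar bound for the heat operator, where there is no finite-dimensional cocycle to reduce. Conjugations are therefore replaced by Schur complements, as in the multiscale analysis of \cite{FS,DG1}.

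As Damanik, Goldstein and Luki\'c did for Schr\"odinger operators \cite{DGL}, we approximate the data by periodic ones and look for estimates which do not depend on the period. The steps are as follows.

\begin{itemize}
\item Inductive step (Proposition \ref{step}). At every scale, the heat operator reduces to a matrix function of size one or two. Because the potential is real, its determinant has at most two real zeros (Lemma \ref{two}), so at most one resonance has to be removed at a time.
\item Size of the cuts (Proposition \ref{cuts}). The spectral curve of a periodic potential is the double of a half-plane with cuts. We show that the cuts are exponentially short and well separated.
\item Period matrix (Proposition \ref{period}). The classical length-area method turns this into a bound on every term of the theta series which solves the periodic problem.
\item Passage to the limit (Section \ref{limit}). This bound gives compactness, and a form of almost periodicity which is uniform in the period.
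\end{itemize}

\noindent The periodic theory of \cite{K,FKT}, stated as Theorem \ref{per}, is the only result that we use without proof, apart from textbook facts.

\subsection*{Notations and a general assumption}

We write $X=(x,y)$. The euclidean norm of $\R^2$ and $\C^2$ is $\|\cdot\|$, and $B(a,t)$ is an open disc in $\R^2$. We set $\nu=(r-r')/10$. A periodic function \textit{does not wind} if it has a continuous periodic logarithm.

\medskip
\noindent\textbf{Assumption:} In Sections \ref{red} and \ref{curve}, $\Gamma=(Q^{-1}\Z)^2$ for some integer $Q$. It carries a symmetric, subadditive, integer-valued \textit{length} $|\gamma|$, vanishing only at $0$, such that $\#\{|\gamma|\leq L\}\leq(2L+1)^{d+2}$ and $|\gamma_1|\leq C_0|\gamma|$. For every $\gamma\neq0$,
\begin{equation}\label{dc}
\text{either }|\gamma_1|\geq\kappa|\gamma|^{-\tau},\quad\text{or }\gamma_1=0\text{ and }|\gamma_2|\geq\kappa|\gamma|^{-\tau}.
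\end{equation}
The potential $u=\sum_\Gamma\hat u(\gamma)e^{i\gamma\cdot X}$ is a real trigonometric polynomial, with $\hat u(\gamma)=0$ whenever $\gamma_1=0$, and
$$|u|_r:=\sum|\hat u(\gamma)|e^{r|\gamma|}\leq\epsilon.$$
The constants $c,C>0$ depend only on $d,\kappa,\tau,C_0,r,r'$, and $\epsilon$ is small in terms of these. None of them depends on $Q$.

\section{Reduction of the heat operator}\label{red}

\subsection{Schur complements}

We look for solutions of
\begin{equation}\label{heat}
\psi_y-\psi_{xx}+u\psi=0
\end{equation}
of the form $\psi=e^{iz\cdot X}\chi(X)$, where $z\in\C^2$ and $\chi$ has frequencies in $\Gamma$. The symbol of $\partial_y-\partial_x^2$ is $z_1^2+iz_2$. Fix $\sigma\in\R^2$ and let
$$E=\sigma_1^2+\sigma_2,\qquad\lambda=\sqrt{\max(1,E)},\qquad Tv=(\lambda v_1,\ v_2+2\sigma_1v_1).$$
In the variable $w=T(z-i\sigma)$ the symbol becomes
$$f(w)=\lambda^{-2}w_1^2-E+iw_2.$$
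In this section we identify $\Gamma$ with $T\Gamma$, keeping the lengths and changing $X$ accordingly. By \eqref{dc}, whatever $\sigma$ is,
\begin{equation}\label{dcT}
\|\gamma\|\geq\kappa|\gamma|^{-\tau}\quad\text{for }\gamma\neq0.
\end{equation}
Also, for real $v$ and $\|w\|\leq1$,
\begin{equation}\label{rel}
|f(v+w)-f(v)|\leq C\|w\|(1+|f(v)|).
\end{equation}

Let $H(w)$ act on $\ell^1(\R^2)$, with the counting measure, by
$$(H(w)\phi)(v)=f(v+w)\phi(v)+\sum_\gamma\hat u(\gamma)\phi(v-\gamma).$$
We write $H=f+\hat u$. A solution $\psi$ as above, with $T(z-i\sigma)=v+is$, gives an element of the kernel of $H(is)$ supported in $v+\Gamma$. There are two symmetries. For real $v$, the operator $H(w+v)$ is conjugate to $H(w)$ by the translation by $v$. Since $u$ is real,
\begin{equation}\label{real}
H(w)(-v,-v')=\overline{H(-\bar w)(v,v')}.
\end{equation}
Accordingly we set $g^*(w)=\overline{g(-\bar w)}$ for a function $g$.

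For a matrix $A(v,v')$ which vanishes unless $v-v'\in\Gamma$, let
$$\|A\|_\rho=\sup_{v'}\sum_v|A(v,v')|e^{\rho|v-v'|}.$$
This norm is submultiplicative, and $\|\hat u\|_\rho\leq\epsilon$ for $\rho\leq r$.

\medskip
\Def Let $M\geq1$. A bounded set $S\subset\R^2$ is \textit{$(\rho,M)$-regular at $w$} if the restriction of $H(w)$ to the complement of $S$ has an inverse $G_S$ with $\|G_S\|_\rho\leq M$. We then define the \textit{extension operator} and the \textit{Schur complement} by
$$\Pi_S=1_S-G_S\hat u1_S,\qquad H_S=1_SH\Pi_S=1_S(f+\hat u-\hat uG_S\hat u)1_S.$$

\noindent They are holomorphic in $w$, by \eqref{rel}. Every $\phi$ in the domain of $H$ satisfies
\begin{equation}\label{rep}
\phi=\Pi_S(\phi|_S)+G_S\big((H\phi)|_{S^c}\big).
\end{equation}
Suppose that $S'\subset S$ and that the restriction of $H_S$ to $S\setminus S'$ has an inverse of norm at most $M_1$. Block inversion shows that $S'$ is $(\rho,M+4M^2M_1)$-regular. Moreover $H_{S'}$ is the Schur complement of $H_S$ onto $S'$, and $\Pi_{S'}$ is $\Pi_S$ composed with the corresponding extension operator of $H_S$.

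\subsection{Reductions}

Given $a,s_0\in\R^2$ and $\delta>0$, let
$$S(t)=B(a,t)\cup B(-a,t),\qquad\Omega_j=\{w:\ \|\Re w\|<j\delta,\ \|\Im w-s_0\|<j\delta^3\}.$$
We divide $S(7\delta)$ into \textit{blocks} and define an \textit{order} $N$, according to one of three types.
\begin{itemize}
\item \textit{Central type}: $a=0$, the blocks are points, and $N=\delta^{-9/(10\tau)}$.
\item \textit{Non-resonant type}: $\|a\|>7\delta$, the blocks are points, and $N=\delta^{-1/(10\tau)}$.
\item \textit{Resonant type}: $2a\in\Gamma\setminus\{0\}$, the blocks are the pairs $\{a+v,-a+v\}$, and $N=\delta^{-9/(10\tau)}$. We call $\pm2a$ the \textit{label}.
\end{itemize}

\Def These data, together with numbers $K$ and $\rho$, form a \textit{reduction} with centre $s_0$ and radius $\delta$ if conditions (R1) to (R4) below hold.
\begin{enumerate}
\item[(R1)] $K\geq\epsilon^{-10^{-8}}$, $\delta\leq K^{-100}$ and $r-\nu+2N^{-1/4}\leq\rho\leq r$. In the resonant type, $|2a|\leq N^{1/8}$.
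\item[(R2)] If $v,v'\in S(7\delta)$ lie in different blocks and $v-v'\in\Gamma$, then $|v-v'|\geq N$.
\item[(R3)] Every union of blocks $S$ with $S(\delta)\subset S\subset S(7\delta)$ is $(\rho,e^{\sqrt N})$-regular at $is$, for $\|s-s_0\|<3\delta^3$.
\end{enumerate}
By (R3) and translation, $S=S(4\delta)$ is regular at every $w\in\Omega_3$. For this set, define on $\Omega_3$
$$\alpha(w)=H_S(w)(a,a),\qquad\Phi(w)(X)=\sum_\gamma\Pi_S(w)(a+\gamma,a)e^{i\gamma\cdot X}.$$
In the resonant type, let also $\beta(w)=H_S(w)(a,-a)$. By \eqref{real}, the restriction of $H_S(w)$ to the block of $a$ is
$$D=\begin{pmatrix}\alpha&\beta\\ \beta^*&\alpha^*\end{pmatrix}\text{ in the resonant type},\qquad D=\alpha\text{ otherwise.}$$
Below, $C^3$ norms refer to the partial derivatives of order $0$ to $3$ in $w$.
\begin{enumerate}
\item[(R4)] The following bounds hold on $\Omega_2$, each with a margin $\delta$ (that is, upper bounds are lowered by $\delta$ and lower bounds are raised by $\delta$).
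\begin{itemize}
\item $\|\alpha\|_{C^3}\leq K$. The function $\Phi(w)$ and its first derivatives in $w$ have norm $|\cdot|_0$ at most $K$. It does not wind, and $|\Phi(w)(X)|\geq1/K$.
\item In the central type, $\|\alpha-q(\cdot-is_0)\|_{C^3}\leq K^{-50}$, where $q(w)=w_1^2+iw_2$.
\item In the other two types, $|d\alpha(w)v|\geq1/K$ for all real unit vectors $v$.
\item In the resonant type, $|\alpha|\leq K^{-50}$ and $\|\beta\|_{C^3}\leq K^{-50}$.
\end{itemize}
\end{enumerate}

\noindent Outside the central type, replacing $a$ by $-a$ replaces $\alpha,\beta,\Phi$ by $\alpha^*,\beta^*,\Phi^*$ and preserves these conditions. The function $\Phi$ will serve to identify the label of a cut of the spectral curve.

\subsection{Removing the resonances}

The next lemma is the analogue of the reduction of the eigenvalues in \cite{Ch}. After a resonance has been removed, there is no other one up to the eighth power of its order.

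\begin{lem}\label{remove}
Let $a_*\in\R^2$ and let $\delta'$ be small, with $\|a_*\|>7\delta'$. If some $\gamma\in\Gamma$ satisfies
$$|\gamma|\leq\delta'^{-1/(10\tau)},\qquad\|2a_*-\gamma\|\leq14\delta',$$
choose the resonant type with $a=\gamma/2$ and $\delta=20\delta'$. Otherwise choose the non-resonant type with $a=a_*$ and $\delta=\delta'$. Then (R2) holds, and $|2a|\leq N^{1/8}$ in the first case.

For small $\delta$, (R2) also holds in the central type, and in the resonant type whenever $|2a|\leq N^{1/8}$.
\end{lem}

\dem By \eqref{dcT}, a non-zero element of $\Gamma$ of norm less than $14\delta$ has length at least $c\delta^{-1/\tau}\geq2N$. This gives (R2) for two points of the same disc, and for any two points in the resonant type when $|2a|\leq N^{1/8}$. In the first case this last inequality holds because $1/10<9/80$. In the second case, (R2) for points of different discs is the absence of $\gamma$. $\Box$

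\begin{lem}\label{first}
Suppose that $H(0)$ has a non-trivial kernel. There is a reduction with centre $0$ and radius $\delta\geq\epsilon^{1/100}$. If it is resonant with label $\gamma$, then $|\beta|\leq2\epsilon e^{-r|\gamma|}$ on $\Omega_3$. If $E\geq1$, then $\|a-(E,0)\|\leq1$.
\end{lem}

\dem We have $E\geq-\epsilon$, since otherwise a Neumann series inverts $H(0)$. Let $\delta'=\epsilon^{1/100}$, $\delta_1=\delta'^{1/2000}$ and $\rho=r$.

If $E\leq\delta_1^4$, take the central type with $\delta=\delta_1$ and $K=\delta_1^{-1/100}$. Then $|f|\geq c\delta_1^2$ outside $S(\delta)$.

If $E>\delta_1^4$, the real zeros of $f$ are $\pm a_*$, where $a_*=(\lambda\sqrt E,0)$, and
$$f(a_*+w)=2\min(1,\sqrt E)\,w_1+\lambda^{-2}w_1^2+iw_2.$$
Choose the type, $a$ and $\delta$ by Lemma \ref{remove}, and let $K=\delta_1^{-10}$. Then $|f|\geq c\delta_1^2\delta'$ outside $S(\delta)$.

In both cases, \eqref{rel} and a Neumann series give (R3), with $\|G_S\|_r\leq\delta'^{-2}$. Hence $\|H_S-f\|_r\leq2\epsilon$ and $|\Phi-1|_0\leq\epsilon\delta'^{-2}$. The first inequality gives the bound on $\beta$. Cauchy estimates between $\Omega_3$ and $\Omega_2$ cost at most a factor $C\delta'^{-9}$, so (R4) follows from the expression of $f$. $\Box$

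\subsection{An auxiliary lemma}

\begin{lem}\label{block}
Consider a reduction, let $\rho^+=\rho-N^{-1/4}$, and let $S$ be $S(\delta)$ or $S(2\delta)$. For $\|s-s_0\|<2\delta^3$,
$$H_S(is)=\mathcal D+F,\qquad\|F\|_{\rho^+}\leq e^{-N^{2/3}}.$$
Here $\mathcal D$ is block diagonal. It equals $D(v+is)$ on the block of $a+v$ and, in the non-resonant type, $\alpha^*(v+is)$ at $-a+v$. Up to $e^{-N^{2/3}}$ in $\ell^1$, the columns of $\Pi_S(is)$ at $a+v$ and $-a+v$ are the Fourier coefficients of $\Phi(v+is)$ and $\Phi^*(v+is)$, centred at these points.
\end{lem}

\dem Let $M=e^{\sqrt N}$. Since $\|H_S-f\|_\rho\leq2M$, (R2) shows that the entries joining different blocks have $\rho^+$-norm at most $2Me^{-N^{3/4}}$.

Fix a point $v_0=\pm a+v$ of $S$, and let $\tilde S=S(4\delta)+v$. By translation, the asserted blocks and columns are exactly those of $H_{\tilde S}(is)$ and $\Pi_{\tilde S}(is)$. Let $\phi$ and $\tilde\phi$ be the columns of $\Pi_S$ and $\Pi_{\tilde S}$ at $v_0$. They agree on the block of $v_0$. By (R2), all other points of $S\cup\tilde S$ in $v_0+\Gamma$ differ from $v_0$ by an element of length at least $N$. Hence $(\phi-\tilde\phi)|_S$ has norm at most $2Me^{-\rho N}$.

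On $S^c$ we have $H\phi=0$, while $H\tilde\phi$ is supported in $\tilde S\setminus S$, where it equals $\hat u\tilde\phi$. So $(H(\phi-\tilde\phi))|_{S^c}$ obeys the same bound. By \eqref{rep}, $\|\phi-\tilde\phi\|_{\ell^1}\leq6M^2e^{-\rho N}$.

On the block of $v_0$, the columns of $H_S$ and $H_{\tilde S}$ differ by $\hat u(\phi-\tilde\phi)$. The weight inside a block is at most $e^{rN^{1/8}}$, and the lemma follows. $\Box$

\subsection{Inductive step}

For a reduction of order $N$, we set
\begin{equation}\label{scales}
\delta'=e^{-N^{1/4}},\qquad\delta_1=\delta'^{1/2000}.
\end{equation}
Since $N\geq\epsilon^{-c}$ and $K\leq\delta^{-1}\leq N^{10\tau}$, each fixed power of $K$ or $\delta^{-1}$ is smaller than $\delta_1^{-1/100}$.

\begin{prop}\label{step}
Consider a reduction. Suppose that $\|s-s_0\|<\delta^3$ and that $H(is)$ has a non-trivial kernel. Then there are $v_*\in B(0,\delta)$ with
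\begin{equation}\label{zero}
|\det D(v_*+is)|\leq\delta'^{10},
\end{equation}
and a new reduction, marked by $+$, with centre $s$ and radius $\delta^+\leq\delta_1$, such that
\begin{equation}\label{nest}
S^+(7\delta^+)\subset B(a+v_*,8\delta_1)\cup B(-a-v_*,8\delta_1)\subset S(2\delta).
\end{equation}
If the new reduction is resonant with label $\gamma$, then either the old one was resonant with the same label, or
\begin{equation}\label{new}
|\gamma|\geq N,\qquad\delta^+=20\delta',\qquad|\beta^+|\leq\epsilon e^{-(r-2\nu)|\gamma|}\ \text{ on }\Omega_3^+.
\end{equation}
\end{prop}

\dem By \eqref{rep}, an element of the kernel has a non-zero restriction to $S(\delta)$, and this restriction is annihilated by $\mathcal D+F$. So some block of $\mathcal D$ has determinant at most $CKe^{-N^{2/3}}$ in modulus. This gives $v_*$ satisfying \eqref{zero}; in the non-resonant type we use $|\alpha^*(v+is)|=|\alpha(-v+is)|$. Write $\Delta(v)=\det D(v+is)$ for $\|v\|<2\delta$.

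\paragraph{First step: the shape of the determinant.}
In the central and resonant types, $\Delta(-v)=\overline{\Delta(v)}$. We introduce a variable $\zeta$ and a function $h$ satisfying the hypotheses of Lemma \ref{two}, with $\ell=d\Im h(0)$.

In the central type, let $\zeta=v$ and $h=-(1-iv_2)\Delta$. By (R4), $h$ is $CK^{-50}$-close in $C^3$ to $-v_1^2-v_2^2-iv_2(1-v_1^2)$. In particular $\|\ell\|^2\geq h(0)$.

In the resonant type, let $\zeta=d\alpha(is)v\in\C\simeq\R^2$ and $h=\Delta=\alpha\alpha^*-\beta\beta^*$. With $\alpha_0=\alpha(is)$ and $\beta_0=\beta(is)$,
\begin{equation}\label{exp}
\alpha=\alpha_0+\zeta+O(K^3|\zeta|^2),\qquad\alpha^*=\bar\alpha_0-\bar\zeta+O(K^3|\zeta|^2).
\end{equation}
By (R4), the Hessian of $\Re h$ is $-2I+O(K^{-40})$, the third derivatives of $h$ are $O(K^5)$, and
\begin{equation}\label{ell}
h(0)=|\alpha_0|^2-|\beta_0|^2,\qquad\ell(\zeta)=2\Im(\bar\alpha_0\zeta)+O(K^{-49}|\beta_0||\zeta|).
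\end{equation}
If $h(0)>0$, then $|\beta_0|<|\alpha_0|$ and $\|\ell\|\geq|\alpha_0|$. So again $\|\ell\|^2\geq h(0)$.

In both types $\Im h$ is odd, so $d\Im h(\zeta)-\ell=O(K^5|\zeta|^2)$. As $K^{-1}\|v\|\leq|\zeta|\leq CK\|v\|$ and $\delta\leq K^{-100}$, the hypotheses of Lemma \ref{two} on $h$ hold. Let $\zeta_*$ correspond to $v_*$.

\paragraph{Second step: choice of the new data.}
We always take $\rho^+=\rho-N^{-1/4}$.

\medskip
\textit{Case 1: the type is central or resonant, and $\|v_*\|\leq\delta_1^2$.} Keep the type, $a$ and $K$, and let $\delta^+=\delta_1$. Since $\Re h=h(0)-(1+O(K^{-40}))|\zeta|^2$, we have $|h(0)|\leq CK^2\delta_1^4$. Therefore
\begin{equation}\label{low1}
|\Delta(v)|\geq cK^{-2}\delta_1^2\quad\text{for }\|v\|\geq\delta_1.
\end{equation}

\textit{Case 2: all other situations.} By Lemma \ref{two} in the central and resonant types, and directly by (R4) in the non-resonant type,
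\begin{equation}\label{low2}
|\Delta(v)|\geq cK^{-2}\delta_1^2\operatorname{dist}(v,Z)-C\delta'^{10},\qquad|d\Delta(v_*)v|\geq cK^{-2}\delta_1^2\|v\|.
\end{equation}
Here $Z=\{v_*\}$ in the non-resonant type, and $Z=\{\pm v_*\}$ otherwise.

Let $\mathcal N$ be the complex ball of radius $100\delta'$ around $v_*+is$. We define functions $g$ and $\Psi$ on $\mathcal N$. In the central and non-resonant types, $g=\alpha$ and $\Psi=\Phi$. In the resonant type, we eliminate one of the two points of the block:
$$t=-\beta^*/\alpha^*,\qquad g=\alpha+t\beta=\det D/\alpha^*,\qquad\Psi=\Phi+t\,e^{-2ia\cdot X}\Phi^*.$$

This requires a choice of sign. By Lemma \ref{two} and \eqref{ell}, we have $|\beta_0|<|\alpha_0|$ and $|\zeta_*|\leq2|\alpha_0|$, and $\zeta_*$ makes a small angle with the line $\R\alpha_0$. Replacing $v_*$ by $-v_*$ if necessary, assume that $\zeta_*$ points in the direction of $-\alpha_0$. By \eqref{exp} and (R4), on $\mathcal N$,
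\begin{equation}\label{elim}
|\alpha^*|\geq|\alpha_0|+\tfrac34|\zeta_*|\geq cK^{-1}\delta_1^2,\qquad|\beta^*|\leq|\alpha_0|+\tfrac14|\zeta_*|.
\end{equation}
Thus $1-|t|\geq|\zeta_*|/(5|\alpha_0|)\geq K^{49}\|v_*\|/5$. On $\mathcal N$ we also have $|\Phi^*|\leq|\Phi|+CK\|v_*\|$ pointwise in $X$. Hence
$$|\Phi|-|t||\Phi^*|\geq K^{48}\|v_*\|/5-CK\|v_*\|\geq\delta_1^2.$$
It follows that $|\Psi|\geq\delta_1^2$, and that $\Psi$ is homotopic to $\Phi$ among functions without zeros.

In all three types, \eqref{zero}, \eqref{low2} and \eqref{elim} now give, on $\mathcal N$,
\begin{equation}\label{model}
|g|\leq\delta'^{1/2},\qquad\|g\|_{C^3}\leq\delta_1^{-9},\qquad|dg(w)v|\geq\delta_1^3\|v\|\quad(v\in\R^2).
\end{equation}
Moreover $\Psi$ does not wind, $|\Psi|\geq\delta_1^2$, and $\Psi$ and its first derivatives have norm at most $\delta_1^{-9}$.

Choose the new type, $a^+$ and $\delta^+$ by applying Lemma \ref{remove} to $a_*=a+v_*$. Let $K^+=\delta_1^{-10}=\delta'^{-1/200}$.

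Suppose that the new type is resonant, with $a^+=\gamma/2$. Then $\gamma/2$ and $-\gamma/2$ lie in different old blocks. Indeed, in the non-resonant type they are distinct points. In the other types they lie in the blocks of $a+v$ and $a-v$, where $\|v-v_*\|\leq7\delta'$, so that $v\neq0$. By (R2), $|\gamma|\geq N$.

In both cases, (R1), (R2) and \eqref{nest} hold for the new data, by \eqref{scales} and Lemma \ref{remove}.

\paragraph{Third step: regularity.}
Let $S'$ be a union of new blocks with $S^+(\delta^+)\subset S'\subset S^+(7\delta^+)$, and let $\|s'-s\|<3(\delta^+)^3$. Apply Lemma \ref{block} at $is'$ with $S=S(2\delta)$, which contains $S'$.

On an old block disjoint from $S'$, \eqref{low1} or \eqref{low2} bounds the determinant at $is$ from below, by $cK^{-2}\delta_1^2$ in Case 1 and by $cK^{-2}\delta_1^2\delta'$ in Case 2. Passing from $s$ to $s'$ changes it by at most $CK^2(\delta^+)^3$, which is much smaller. An old block can meet $S'$ without being contained in it only in Case 2 with the resonant old type. The remaining diagonal entry is then bounded below by \eqref{elim} or its mirror image.

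So the restriction of $\mathcal D$ to $S\setminus S'$ has an inverse with entries at most $\delta'^{-2}$. Its $\rho^+$-norm is at most $2\delta'^{-2}e^{rN^{1/8}}\leq e^{3N^{1/4}}$. Adding $F$ at most doubles this bound. Therefore $S'$ is $(\rho^+,e^{3\sqrt N})$-regular at $is'$. Since $N^+\geq e^{cN^{1/4}}$, this proves (R3).

It also gives $\|H_{S'}-f\|_{\rho^+}\leq\epsilon e^{3\sqrt N}$. For a new label $\gamma$, we know that $|\gamma|\geq N$ and $\rho^+\geq r-\nu$, and \eqref{new} follows.

\paragraph{Conclusion.}
Let $w=v+is'\in\Omega_3^+$ and take $S'=S^+(4\delta^+)+v$. The Schur complement onto $S'$ and the extension operator of $\mathcal D+F$ differ from those of $\mathcal D$ by at most $CK^2\delta'^{-4}e^{-N^{2/3}}$. Together with Lemma \ref{block}, this shows that, up to an error $e^{-N^{2/3}/2}$,
\begin{itemize}
\item in Case 1, $D^+(w)=D(w)$ and $\Phi^+(w)=\Phi(w)$;
\item in Case 2, $\alpha^+(w)=g(a^+-a+w)$ and $\Phi^+(w)=\Psi(a^+-a+w)$.
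\end{itemize}
By Cauchy estimates, the errors are at most $\delta'^{10}$ in $C^3(\Omega_2^+)$. In Case 1, (R4) is inherited: the margin drops from $\delta$ to $\delta_1$, which absorbs these errors and the change of centre. In Case 2, (R4) follows from \eqref{model}, from the bounds on $\Psi$, and from \eqref{new} with a Cauchy estimate. $\Box$

\section{Uniform estimates for periodic potentials}\label{curve}

\subsection{The spectral curve}

We quote the periodic theory in the following form. Part (a) is due to Krichever \cite[Chapter I, \S2]{K}; see also the study of heat curves in \cite{FKT}. Part (b) is the solution formula for the KP equation proved in the last chapter of \cite{FKT}. Neither part requires smallness.

\begin{thm}\label{per}
Let $u$ be a real analytic, real-valued function with frequencies in $\Gamma=(Q^{-1}\Z)^2$, such that $\hat u(\gamma)=0$ whenever $\gamma_1=0$. There are a set $J\subset\{\gamma\in\Gamma:\gamma_1>0\}$ and a locally finite family of disjoint segments
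$$I_\gamma\subset\{p\in\C:\Re p=\gamma_1/2\},\qquad\gamma\in J,$$
with the following properties. Let $\Sigma_+$ be the half-plane $\Re p>0$ cut along these segments. Its boundary consists of the imaginary axis and of the closed curves $A_\gamma$ formed by the two sides of $I_\gamma$. Let $\overline\Sigma_+$ be this bordered surface and $\Sigma$ its double.
\begin{enumerate}
\item[(a)] There is a continuous map $z=(p,z_2):\overline\Sigma_+\to\C^2$, holomorphic inside, with $\Re z=0$ on the imaginary axis and $\Re z=\gamma/2$ on $A_\gamma$. For each $P\in\overline\Sigma_+$, equation \eqref{heat} has a non-zero solution $\psi_P=e^{iz(P)\cdot X}\chi_P(X)$, where $\chi_P$ has frequencies in $\Gamma$. When normalized by $\psi_P(0)=1$, it extends meromorphically in $P$ to $\Sigma$, is real on the boundary of $\Sigma_+$, and has its poles on the curves $A_\gamma$. The translates of $u$ have the same $\Sigma$ and $z$.
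\item[(b)] For $n\in\Z^J$ with finite support, let $\omega_n$ be the square integrable holomorphic form on $\Sigma$ with period $n_\gamma$ on each $A_\gamma$. Let
$$B(n)=\frac{\pi i}2\int_\Sigma\omega_n\wedge\bar\omega_n,\qquad\Theta(X,\varphi)=\sum_ne^{-B(n)}\exp\Big(i\sum_\gamma n_\gamma(\gamma\cdot X+\varphi_\gamma)\Big).$$
There are $\varphi^0,W\in\R^J$ such that $-2\partial_x^2\log\Theta(X,\varphi^0+tW)$ solves \eqref{kp} and equals $u$ at $t=0$.
\end{enumerate}
\end{thm}

\rem This is the usual theta-function formula. The period matrix is purely imaginary, and by Riemann's bilinear relation $B$ is $\pi$ times the quadratic form of its imaginary part. The wave vector of the phase attached to $A_\gamma$ is the period of $dz$ on the dual cycle, namely $\gamma$. The usual additive constant vanishes because $u$ has zero mean.

\medskip
We need one consequence of (a):
\begin{equation}\label{wind}
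\chi_P\text{ does not wind, for }P\in\Sigma_+.
\end{equation}
Indeed, suppose that $\psi_P(X_0)=0$ for some $P$ outside the curves $A_\gamma$. Then the normalized solution for $u(\cdot+X_0)$ has a pole at $P$, which is excluded. So the winding numbers of $\chi_P$ are defined and continuous outside these curves. They vanish on the imaginary axis, where $\chi_P$ is real.

\subsection{Size and position of the cuts}

Fix $\sigma$ as in Section \ref{red}, and write $T(z(P)-i\sigma)=v(P)+is(P)$. The next lemma locates $v(P)$ itself, and not only its class modulo $\Gamma$.

\begin{lem}\label{locate}
Consider a reduction, and let $P\in\overline\Sigma_+$ satisfy $\|s(P)-s_0\|<\delta^3$. For one choice of sign, $v=\pm v(P)-a$ satisfies
$$\|v\|<2\delta,\qquad|\det D(v+is(P))|\leq\delta_1^{1/2}.$$
\end{lem}

\dem Suppose first that $P\in\Sigma_+$ and $2v(P)\notin\Gamma$. Iterate Proposition \ref{step} with $s=s(P)$. This gives reductions with radii $\delta_{(j)}\to0$ and nested sets $S_j=S_j(7\delta_{(j)})$. By \eqref{rep}, each $S_j$ meets $v(P)+\Gamma$.

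If the $j$-th reduction is central or resonant, then $2v(P)$ is within $14\delta_{(j)}$ of $\Gamma$. So the reductions are non-resonant for large $j$. The sets $S_j$ are uniformly bounded and $\Gamma$ is discrete. Hence, by (R2), $S_j$ contains exactly one point $v'$ of $v(P)+\Gamma$ when $j$ is large.

By \eqref{rep}, the element of the kernel given by $\psi_P$ is a multiple of the column at $v'$ of the extension operator. By Lemma \ref{block} and (R4), $e^{i(v(P)-v')\cdot X}\chi_P$ does not wind. In view of \eqref{wind}, $v'=v(P)$.

So $v(P)$ lies in all the sets $S_j$. By \eqref{nest} for the first step, $\|v-v_*\|<8\delta_1$ for one choice of sign. With \eqref{zero}, this gives $\|v\|\leq\frac32\delta$ and $|\det D(v+is)|\leq CK^2\delta_1\leq\delta_1^{1/2}$.

The points excluded at the beginning lie on a discrete family of vertical lines, so the general case follows by continuity. $\Box$

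\begin{prop}\label{cuts}
For $\gamma\in J$, the length of $I_\gamma$ is at most
$$l_\gamma:=\epsilon^{9/10}e^{-(r-3\nu)|\gamma|}.$$
Its distance to the imaginary axis, and to every other cut $I_{\gamma'}$ with $|\gamma'|\leq|\gamma|$, is at least
$$d_\gamma:=\epsilon^{1/10}e^{-5|\gamma|^{1/4}}.$$
\end{prop}

\dem Choose $P_0\in A_\gamma$ and take $\sigma=\Im z(P_0)$, so that $s(P_0)=0$. Start from Lemma \ref{first} and iterate Proposition \ref{step} with $s=0$. By Lemma \ref{locate}, $T\gamma/2$ belongs to the set $S(2\delta)$ of each of these reductions. For the first one, this gives $\lambda\leq C|\gamma|$. As soon as the order exceeds $|\gamma|$, (R2) forces $\pm T\gamma/2$ to form a block. The reduction is then resonant with label $T\gamma$.

Consider the first reduction with this label, and take $a=T\gamma/2$. By Lemma \ref{first} or by \eqref{new},
$$\delta\geq\epsilon^{1/100}e^{-|\gamma|^{1/4}},\qquad|\beta|\leq\tfrac23b,\quad\text{where }b=3\epsilon e^{-(r-2\nu)|\gamma|}.$$
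In particular $b\leq\delta^4$. Since $N\geq|\gamma|^8$ and $N\geq\epsilon^{-c}$, we also have $\delta_1^{1/2}\leq b^2/2$.

For $P\in\overline\Sigma_+$, let $w=v(P)-a+is(P)$, so that $w_1=\lambda(p(P)-p(P_0))$. Suppose that $\|\Im w\|<\delta^3$. The sign in Lemma \ref{locate} is $+$, because $\Re p\geq0$ and $a_1\geq cN^{-\tau/8}>2\delta$. Hence
$$\|\Re w\|<2\delta,\qquad\min(|\alpha(w)|,|\alpha^*(w)|)\leq b.$$
Taking $P=P_0$ gives $|\alpha(0)|=|\alpha^*(0)|\leq b$. So one of the complex linear forms $L=d\alpha(0)$ and $L=d\alpha^*(0)$ satisfies $|Lw|\leq2b+CK\|w\|^2$.

Now $\|L\|\leq CK$, and $|Lv|\geq\|v\|/K$ for real $v$. This gives
$$|w_2|\leq K|Lw|+CK^2|w_1|,\qquad\|\Im w\|\leq K|Lw|+CK^2\|\Re w\|.$$
Absorbing the quadratic term, we obtain
\begin{equation}\label{local}
\|\Im w\|<\delta^3\ \Longrightarrow\ \|w\|\leq CK^2\big(b+\min(|w_1|,\|\Re w\|)\big).
\end{equation}

On $A_\gamma$ we have $\Re w=0$, and $CK^2b<\delta^3/2$. By connectedness, \eqref{local} gives $\|w\|\leq CK^2b$ on the whole of $A_\gamma$. Since $\lambda\geq1$ and $K^2\leq\delta^{-1/50}$, the length of $I_\gamma$ is at most $CK^2b\leq l_\gamma$.

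By \eqref{dc}, the distance from $I_\gamma$ to the imaginary axis is at least $c|\gamma|^{-\tau}\geq d_\gamma$. The same holds for the distance to $I_{\gamma'}$ if $|\gamma'|\leq|\gamma|$ and $\gamma_1'\neq\gamma_1$.

Suppose finally that $\gamma'_1=\gamma_1$, and that the two cuts are at a distance less than $\delta^4/\lambda$. Join $P_0$ to $A_{\gamma'}$ by following $A_\gamma$ and then the vertical line, passing on the right of any cut in between. Along this path $|w_1|\leq CK^2\delta^4$. By \eqref{local} and connectedness, $\|w\|<\delta^3$ on the whole path. At its end, however,
$$\|\Re w\|=\tfrac12\|T(\gamma'-\gamma)\|\geq c|\gamma|^{-\tau}\geq cN^{-\tau/8}>\delta,$$
a contradiction. Since $\delta^4/\lambda\geq d_\gamma$, the proof is complete. $\Box$

\subsection{The period matrix}

\begin{prop}\label{period}
For every $n\in\Z^J$ with finite support,
$$B(n)\geq\sum_\gamma|n_\gamma|\Big((r-5\nu)|\gamma|+\tfrac35\log\tfrac1\epsilon\Big).$$
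\end{prop}

\dem Let $\mathbb D_\gamma$ be the closed disc of radius $R_\gamma=\epsilon^{1/4}e^{-\nu|\gamma|}$ centred at the middle of $I_\gamma$. We have $l_\gamma<R_\gamma<d_\gamma/4$. Write $\gamma\prec\gamma'$ if $\gamma\neq\gamma'$, $|\gamma|\leq|\gamma'|$, and the two discs meet. In that case $d_{\gamma'}\leq2R_\gamma$, and so
\begin{equation}\label{gap}
|\gamma'|\geq c\big(|\gamma|+\log\tfrac1\epsilon\big)^4\geq\big(|\gamma|+\log\tfrac1\epsilon\big)^3.
\end{equation}

Let $\mathcal T_\gamma$ be the set of $t\in[l_\gamma,R_\gamma]$ such that the circle of radius $t$ concentric with $\mathbb D_\gamma$ avoids every $\mathbb D_{\gamma'}$ with $\gamma\prec\gamma'$. These circles lie in $\Sigma_+$, and circles attached to different $\gamma$ are disjoint. Each of them surrounds $I_\gamma$, and possibly some cuts $I_{\gamma'}$ with $\gamma\prec\gamma'$.

By \eqref{gap}, $\sum_{\gamma'\succ\gamma}2R_{\gamma'}/l_\gamma\leq1$. Hence $m_\gamma=\int_{\mathcal T_\gamma}dt/t$ satisfies
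$$(r-4\nu)|\gamma|+\tfrac{13}{20}\log\tfrac1\epsilon-1\leq m_\gamma\leq C\big(|\gamma|+\log\tfrac1\epsilon\big).$$
Fix $\gamma'$. The elements $\gamma\prec\gamma'$ have distinct lengths, because $4R_\gamma<d_\gamma$. By \eqref{gap} there are at most $|\gamma'|^{1/3}$ of them, and if there is one then $|\gamma'|\geq\log^3\frac1\epsilon$. Therefore
\begin{equation}\label{anc}
\sum_{\gamma\prec\gamma'}m_\gamma\leq C|\gamma'|^{2/3}\leq\nu|\gamma'|.
\end{equation}

Write $\omega_n=g(p)\,dp$ on $\Sigma_+$. The periods $n_\gamma$ are real, so the two halves of $\Sigma$ contribute equally to $B(n)$, and $B(n)=2\pi\int_{\Sigma_+}|g|^2$. Let $q_\gamma(t)$ be the period of $\omega_n$ on the circle of radius $t\in\mathcal T_\gamma$. It is an integer, so
$$q_\gamma(t)^2\geq|q_\gamma(t)|\geq|n_\gamma|-\sum_{\gamma'\succ\gamma}|n_{\gamma'}|.$$
By the Cauchy--Schwarz inequality, the integral of $|g|^2$ on this circle is at least $q_\gamma(t)^2/(2\pi t)$. Thus
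$$B(n)\geq\sum_\gamma\int_{\mathcal T_\gamma}q_\gamma(t)^2\frac{dt}t\geq\sum_{\gamma'}|n_{\gamma'}|\Big(m_{\gamma'}-\sum_{\gamma\prec\gamma'}m_\gamma\Big),$$
and \eqref{anc} concludes the proof. $\Box$

\begin{prop}\label{unif}
Let $u(t)$ be the solution given by Theorem \ref{per}. Then $|u(t)|_{r-7\nu}\leq C\epsilon^{3/5}$ for all $t$. For each $\varrho>0$ there is an integer $m$, independent of $Q$, such that among any $m$ real numbers there are two, $t'$ and $t''$, with
$$\sup_t|u(t+t')-u(t+t'')|_{r'}\leq\varrho.$$
\end{prop}

\dem By Proposition \ref{period} and the subadditivity of the length, the term of index $n$ in $\Theta(\cdot,\varphi)$ has norm $|\cdot|_{r-6\nu}$ at most $\prod_\gamma(\epsilon^{3/5}e^{-\nu|\gamma|})^{|n_\gamma|}$. Summing over $n$,
$$|\Theta(\cdot,\varphi)-1|_{r-6\nu}\leq C\epsilon^{3/5},\qquad|\Theta(\cdot,\varphi)-\Theta(\cdot,\varphi')|_{r-6\nu}\leq C\sum_\gamma e^{-\nu|\gamma|}|e^{i\varphi_\gamma}-e^{i\varphi'_\gamma}|.$$
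These norms are submultiplicative and $|\gamma_1|\leq C_0|\gamma|$. So the same two bounds hold for $-2\partial_x^2\log\Theta$, in place of $\Theta-1$, in the norm $|\cdot|_{r-7\nu}$. This proves the first assertion, and it gives
$$\sup_t|u(t+t')-u(t+t'')|_{r'}\leq C\sum_\gamma e^{-\nu|\gamma|}|e^{it'W_\gamma}-e^{it''W_\gamma}|.$$
Choose $L$, independently of $Q$, so that the terms with $|\gamma|>L$ contribute at most $\varrho/2$. There remain at most $(2L+1)^{d+2}$ phases, and the pigeonhole principle gives $m$. $\Box$

\section{Proof of the main theorem}\label{limit}

\paragraph{Periodic approximations.}
For a large integer $Q$, choose $\xi^Q,\eta^Q\in(Q^{-1}\Z)^d$ within $1/Q$ of $\xi,\eta$ in each coordinate. Let
$$k^Q=(k\cdot\xi^Q,k\cdot\eta^Q),\qquad L_Q=\lfloor(\kappa Q/2)^{1/(\tau+1)}\rfloor.$$
By \eqref{dc0}, $|k\cdot\xi^Q|\geq\frac\kappa2|k|^{-\tau}$ for $0<|k|\leq L_Q$. On $\Gamma=(Q^{-1}\Z)^2$, define
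$$|\gamma|=\min\{|k|+L_Q|j|:\ \gamma=k^Q+j/Q,\ k\in\Z^d,\ j\in\Z^2\}.$$
If $0<|\gamma|<L_Q$, then $\gamma=k^Q$ with $|k|=|\gamma|$, so $|\gamma_1|\geq\frac\kappa2|\gamma|^{-\tau}$. If $|\gamma|\geq L_Q$, each non-zero coordinate of $\gamma$ has modulus at least $1/Q\geq\kappa2^{-\tau-2}|\gamma|^{-\tau-1}$. So the general assumption on $\Gamma$ holds, with $(\kappa2^{-\tau-2},\tau+1)$ in place of $(\kappa,\tau)$ and with $C_0=|\xi|+1$.

Moreover, $k\mapsto k^Q$ is a length-preserving bijection from $\{|k|<L_Q/2\}$ onto $\{|\gamma|<L_Q/2\}$. The potential
$$u^Q=\sum_{0<|k|<L_Q/2}\hat U_0(k)e^{ik^Q\cdot X}$$
satisfies the general assumption. Let $u^Q(t)$ be the corresponding solution, to which Proposition \ref{unif} applies.

\paragraph{Existence.}
For fixed $k\neq0$ and large $Q$, the coefficient $\hat u^Q(k^Q,t)$ satisfies \eqref{kpf}, with $k^Q$ in place of $(\xi_k,\eta_k)$ and with the convolution taken on $\Gamma$. The right-hand side is bounded uniformly in $Q$ and $t$. By the Arzel\`a--Ascoli theorem and a diagonal argument, along a subsequence,
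$$\hat u^Q(k^Q,t)\to\hat U(k,t)\quad\text{for every }k,\text{ locally uniformly in }t.$$
The uniform bound on $|u^Q(t)|_{r-7\nu}$ controls the tails of the convolutions. So $U$ is a real solution of \eqref{kpf} with initial value $U_0$, and
$$|U(\cdot,t)|_{r-7\nu}\leq C\epsilon^{3/5}\leq\epsilon^{1/2}.$$
Since $r-7\nu>r'$, this proves assertion 1 and the continuity of $t\mapsto U(\cdot,t)$ in the norm $|\cdot|_{r'}$.

\paragraph{Almost periodicity.}
Let $\varrho>0$, let $m$ be given by Proposition \ref{unif}, and take any $m$ real numbers. One pair $t',t''$ among them satisfies the conclusion of that proposition for infinitely many $Q$ in our subsequence. By Fatou's lemma,
$$\sup_t|U(\cdot,t+t')-U(\cdot,t+t'')|_{r'}\leq\varrho.$$
So the time translates of $U$ form a totally bounded set for the uniform norm. By Bochner's criterion, $U$ is almost periodic.

\paragraph{Uniqueness.}
Let $U,V$ be two solutions and $Y=U-V$. The linear term in \eqref{kpf} does not contribute to $\partial_t|\hat Y(k)|^2$. Let $\partial=\xi\cdot\nabla_\theta$. Integrating in time, summing over $k$, and integrating by parts on the torus, we get
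$$\|Y(t)\|_{L^2}^2-\|Y(0)\|_{L^2}^2=6\int_0^t\!\!\int Y\,\partial\big((U+V)Y\big)=3\int_0^t\!\!\int Y^2\,\partial(U+V).$$
The summation is justified by the local bound on $\sum|k|(|\hat U(k)|+|\hat V(k)|)$, which also bounds $\partial(U+V)$. If $Y(0)=0$, Gronwall's lemma gives $Y=0$. This proves Theorem \ref{main}. $\Box$

\section{Appendix: functions with two zeros}

\begin{lem}\label{two}
There is an absolute constant $\mu_0>0$ such that the following holds for $\mu\leq\mu_0$, with absolute constants $c,C$. Let $h$ be a complex-valued $C^2$ function on an open convex subset of $\R^2$ which is symmetric about $0$. Suppose that $h(-\zeta)=\overline{h(\zeta)}$ and that, with $\ell=d\Im h(0)$,
$$\|\operatorname{Hess}\Re h+2I\|\leq\mu,\qquad\|d\Im h(\zeta)-\ell\|\leq\mu|\zeta|,\qquad\|\ell\|^2\geq h(0).$$
Let $\zeta_*\neq0$ satisfy $|h(\zeta_*)|\leq\mu|\zeta_*|^2$. Then
\begin{enumerate}
\item $|h(0)-|\zeta_*|^2|\leq C\mu|\zeta_*|^2$, and the angle between $\zeta_*$ and $\ker\ell$ is at most $C\mu$;
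\item $|h(\zeta)|\geq c|\zeta_*|\min_\pm|\zeta\mp\zeta_*|-|h(\zeta_*)|$ for all $\zeta$;
\item $|dh(\zeta_*)\zeta|\geq c|\zeta_*||\zeta|$ for all $\zeta\in\R^2$.
\end{enumerate}
\end{lem}

\dem Replacing $h$ by $|\zeta_*|^{-2}h(|\zeta_*|\,\cdot)$, we may assume that $|\zeta_*|=1$. As $\Re h$ is even, $\Re h=h(0)-(1+O(\mu))|\zeta|^2$. Evaluating at $\zeta_*$ gives $h(0)=1+O(\mu)$, hence $\|\ell\|\geq1/2$. For $|\zeta|\geq3$ we have $|\Re h|\geq|\zeta|^2/2$, which gives assertion 2 in this region.

Rotate the coordinates so that $\ell(\zeta)=\|\ell\|\zeta_2$, and let $\tilde h=\Re h+i\Im h/\|\ell\|$. Then $|\tilde h|\leq2|h|$, and likewise for the differentials. For $|\zeta|\leq3$, the function $\tilde h$ is $O(\mu)$-close in $C^1$ to
$$h_0=1-|\zeta|^2+i\zeta_2,$$
whose only zeros are the simple zeros $(\pm1,0)$. So $\zeta_*$ is within $C\mu$ of one of them, which completes the proof of assertion 1.

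Outside the discs of radius $1/10$ around these zeros, $|\tilde h|\geq c$. On each disc, $d\tilde h$ is within $1/2$ of the constant matrix $\operatorname{diag}(\mp2,1)$. This gives assertion 3. By convexity, it also gives $|\tilde h(\zeta)-\tilde h(\zeta_*)|\geq|\zeta-\zeta_*|/2$ on the disc containing $\zeta_*$. The other disc is treated by symmetry, and assertion 2 follows. $\Box$

\end{document}
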